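\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{assump}{Assumption}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\g}{\mathfrak{g}}
\allowdisplaybreaks

\begin{document}
\title{A spectral gap for two-dimensional Yang--Mills Langevin dynamics,
uniform in the lattice spacing and in the volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Langevin dynamics of a lattice gauge theory is used both to sample its Gibbs measure and to construct its continuum limit. Its relaxation time is known to be bounded at strong coupling, but these bounds are lost as the lattice spacing tends to zero. We consider the two-dimensional Yang--Mills theory with heat kernel action and a compact, simply connected structure group. We prove a Poincar\'e inequality whose constant is independent of the lattice spacing, of the volume and of the boundary condition. The measure in a box is treated as a conditional measure on a level set of the boundary holonomy, and the dynamics is split into two parts, each of which dominates an Ornstein--Uhlenbeck process. That the two parts jointly relax the system is shown by comparison with an unconstrained process, through the limit map of a gradient flow.
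\end{abstract}

\section{Introduction}

Stochastic quantization \cite{PW} studies a Euclidean field theory through a Langevin dynamics which leaves its measure invariant. The basic quantitative question is whether this dynamics keeps a spectral gap when the ultraviolet and infrared cut-offs are removed. For gauge theories the question also has a practical side, since simulations can slow down drastically near the continuum limit.

Let $G$ be a compact connected Lie group, and let $p_r$ be the heat kernel of $\frac12\Delta$ on $G$ with respect to normalized Haar measure. A configuration $U=(U_e)$ assigns an element of $G$ to each edge of a square lattice, with $U_{-e}=U_e^{-1}$. The two-dimensional Yang--Mills measure is
\begin{equation}\label{ym}
d\mu=\frac1Z\prod_{p}p_\epsilon(U_p)\prod_e dU_e ,
\end{equation}
where $U_p$ is the holonomy around the plaquette $p$ and $\epsilon>0$ is the area of a plaquette. The continuum limit, or weak coupling limit, is $\epsilon\to0$, and \eqref{ym} is exactly the lattice marginal of the continuum measure \cite{Dr,GKS}. We consider \eqref{ym} on rectangles with frozen boundary edges, on tori, and on $\mathbb Z^2$. In the last case $\mu$ is the measure whose marginal on each rectangle is \eqref{ym} with all edges free.

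The Langevin dynamics is the diffusion with Dirichlet form
\begin{equation}\label{form}
\mathcal E(f)=\sum_e\int|\nabla_ef|^2\,d\mu ,
\end{equation}
where the sum runs over the edges that are not frozen. If we write $U_e=\exp(\sqrt\epsilon A_e)$, then \eqref{form} is a Riemann sum for the expectation of $\int|\delta f/\delta A|^2dx$. Time is therefore already measured in continuum units.

In the literature, the continuum dynamics on the torus was constructed by Chandra, Chevyrev, Hairer and Shen \cite{CCHS}. Chevyrev and Shen \cite{CS} proved that it is the limit of lattice dynamics and that it preserves the Yang--Mills measure. Shen, Zhu and Zhu \cite{SZZ} obtained Poincar\'e and log-Sobolev inequalities for the Wilson action in any dimension, uniformly in the volume, by the Bakry--\'Emery criterion. Their result requires strong coupling, the regime opposite to the continuum limit. In two dimensions, spatial mixing and a bounded perturbation argument give a gap for each fixed $\epsilon$, but the bound is exponentially small in a power of $1/\epsilon$. For scalar fields, bounds that survive the continuum limit are known \cite{BD}. To our knowledge no such bound was available for non-abelian gauge fields. This leaves two questions.

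\medskip
(Q1) \textit{In a domain of fixed physical size, does the spectral gap stay bounded away from zero as $\epsilon\to0$?}

\smallskip
(Q2) \textit{Is the bound also uniform in the volume, so that the dynamics on the whole plane has a gap that survives the continuum limit?}
\medskip

We answer both questions affirmatively when $G$ is simply connected, for instance $G=SU(N)$. Theorem~\ref{main} in Section~\ref{sec4} states that
\begin{equation}\label{PI}
\Var_\mu(f)\le C\,\mathcal E(f)
\end{equation}
holds on $\mathbb Z^2$ for all $\epsilon>0$, with $C$ depending only on $G$. The same is true on rectangles, with any boundary condition, and on tori, as long as their physical side lengths are bounded below. The function $f$ need not be gauge invariant.

Let us explain the approach. Freezing the boundary of a box amounts to conditioning on a level set $\{\xi=g\}$ of the boundary holonomy $\xi$. This setting resembles that of the work of Zhang \cite{Zh} on sampling conditional measures on level sets.

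That work shows that one conditional measure is invariant for a whole family of diffusions, one for each diffusion matrix, and that this matrix can be chosen so as to remove stiffness. We use two degenerate dynamics, which move only the horizontal edges or only the vertical edges. Each of them controls a Gaussian variable and leaves one path in $G$ unchanged. Question (Q1) thus becomes a question about the correlation between two paths $X$ and $Y$, in which the lattice no longer appears.

An idea from \cite{Zh} is to reach the conditional measure from an unconstrained process, by applying the limit map $\Theta$ of the gradient flow of the squared distance to the constraint. We use $\Theta$ to replace the pinned path $X$, whose drift is singular, by a free path with a square integrable drift. For the free path we can show that the Gaussian fluctuations of the field average out a fixed fraction of the drift. This is where we use that $G$ is non-abelian.

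Several other ingredients come from earlier work. The description of the field by a Brownian sheet is due to \cite{Dr,GKS}, and its conditioning on a holonomy to Sengupta \cite{Se}. Group-valued sheets are studied in \cite{No,DS}. On path groups the map $\Theta$ was already used by Gross \cite{Gr1}, and we rely on his ergodicity theorem \cite{Gr2}. We also use the spectral gap criterion of Miclo and Wang \cite{Mi,Wa}, and the bisection method of \cite{Ma,BCC}.

The paper is organized as follows. Section~\ref{sec2} reduces (Q1) to the two paths, Section~\ref{sec3} answers (Q1), and Section~\ref{sec4} answers (Q2). Conclusions are drawn in Section~\ref{sec5}. Appendix~\ref{appA} contains facts about the sheet, and Appendix~\ref{appB} contains the two longer proofs of Section~\ref{sec3}. The following assumption is in force throughout.

\begin{assump}
The Lie group $G$ is compact, connected and simply connected. Its Lie algebra $\g$, which is then semisimple, carries an $\Ad$-invariant inner product.
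\end{assump}

We write $\one$ for the identity and $\dd(u)$ for the distance from $u$ to $\one$. We fix a smooth $\Ad$-equivariant map $\Log:G\to\g$ which inverts $\exp$ near $\one$. Relative entropy is denoted by $H(\cdot|\cdot)$.

\section{Two linear dynamics on the level set of the holonomy}\label{sec2}

Consider the rectangle $[0,m]\times[0,n]$, whose area is $T=mn\epsilon$. Let $\Gamma_{ij}(U)$ be the holonomy along the loop
\[
(0,0)\to(0,j)\to(i,j)\to(i,0)\to(0,0).
\]
A gauge transformation $(k_v)$ replaces $U_{vv'}$ by $k_vU_{vv'}k_{v'}^{-1}$. The transformations with $k_{(0,0)}=\one$ preserve all $\Gamma_{ij}$. Exactly one of them brings $U$ into the axial gauge, in which the vertical edges and the bottom edges equal $\one$. In this gauge the edge from $(i-1,j)$ to $(i,j)$ carries $U_{ij}=\Gamma_{i-1,j}^{-1}\Gamma_{ij}$.

We embed these variables in a field on the unit square. For a continuous $\g$-valued semimartingale $v$, let $\dev(v)$ be the solution of $dx=x\circ dv$ with $x_0=\one$. Let $\omega(s,t)$ be a $\g$-valued Brownian sheet with covariance $T(s\wedge s')(t\wedge t')\,\mathrm{id}$, and let $\mathcal F_t=\sigma(\omega(\cdot,r),\,r\le t)$. We set
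\[
\Gamma(\cdot,t)=\dev(\omega(\cdot,t)),\qquad X_s=\Gamma(s,1),\qquad Y_t=\Gamma(1,t),\qquad \xi=\Gamma(1,1),
\]
and call $\Gamma$ a field of area $T$. We decompose
\[
\omega(s,t)=t\,w_s+\beta(s,t),\qquad w=\omega(\cdot,1).
\]
Then $X=\dev(w)$ generates the same $\sigma$-field as $w$, and the Gaussian field $\beta$ is independent of $X$. The following facts are proved in Appendix~\ref{appA}.

\begin{lemma}\label{facts}
\begin{enumerate}
\item For $t_0<1$, the field $\Gamma(s,t)\Gamma(s,t_0)^{-1}$, $t\ge t_0$, is independent of $\mathcal F_{t_0}$. After rescaling $[t_0,1]$ to $[0,1]$, it is a field of area $T(1-t_0)$.
\item The array $(\Gamma(i/m,j/n))$ has the law of $(\Gamma_{ij})$ under \eqref{ym} with all edges free.
\item The fields $\Gamma(s,t)$ and $\Gamma(t,s)^{-1}$ have the same law.
\item For fixed $t$ we have $\Gamma(s,t)=\Xi_s\dev(tw)_s$, where $\Xi$ is a Brownian motion on $G$ of variance $Tt(1-t)$, independent of $X$.
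\item The path $Y$ is a Brownian motion on $G$ of variance $T$. It satisfies $dY=(\circ\,dB)\,Y$, where
\[
B_t=\int_0^t\!\!\int_0^1\Ad(\Gamma(s,r))\,\omega(ds,dr).
\]
\end{enumerate}
\end{lemma}

Let $P$ be the law of $X$, and let $\nu_g$ be the corresponding Brownian bridge measure from $\one$ to $g$. Let $\PP_g$ be the law of the field conditioned on $\xi=g$. Under $\PP_g$, both $X$ and $Y$ have law $\nu_g$, and $\beta$ is still independent of $X$. We need these statements only for almost every $g$.

The next result says that each of the two dynamics relaxes everything except one path.

\begin{prop}\label{linear}
Let $f$ be a smooth function of $(\Gamma_{ij})$, regarded also as a function of $U$ and of the field $\Gamma$. Then, almost surely,
\[
\Var(f|X)\le n^2\epsilon\,\E\Big[\sum_{e\ \mathrm{horizontal}}|\nabla_ef|^2\,\Big|\,X\Big],\qquad
\Var(f|Y)\le m^2\epsilon\,\E\Big[\sum_{e\ \mathrm{vertical}}|\nabla_ef|^2\,\Big|\,Y\Big],
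\]
where both sums run over interior edges only.
\end{prop}

\begin{proof}
Each $|\nabla_ef|^2$ is gauge invariant, so it is a function of $(\Gamma_{ij})$ and may be computed in the axial gauge. The Cameron--Martin space of $\beta$ consists of the $h$ which vanish for $s=0$, for $t=0$ and for $t=1$, with norm
\[
\|h\|^2=T^{-1}\iint|\partial_s\partial_th|^2 .
\]
The variable $U_{ij}$ is the development of $\omega(\cdot,j/n)$ over $[(i-1)/m,i/m]$. Its derivative in the direction $h$ therefore has length
\[
c_{ij}\le\int_{(i-1)/m}^{i/m}|\partial_sh(s,j/n)|\,ds ,
\]
and $c_{in}=0$. By the Cauchy--Schwarz inequality,
\[
\sum_{i,j}c_{ij}^2\le\frac1m\sum_{j}\int_0^1|\partial_sh(s,j/n)|^2ds\le\frac nm\,T\|h\|^2=n^2\epsilon\|h\|^2 .
\]
The Gaussian Poincar\'e inequality for $\beta$, with $X$ fixed, gives the first estimate. The second follows from the first by Lemma~\ref{facts}(3).
\end{proof}

\section{Spectral gap of the conditional measure}\label{sec3}

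In view of Proposition~\ref{linear}, we have to bound the variance under $\PP_g$ by
\[
\mathcal D(f)=\big\|f-\E[f|X]\big\|^2+\big\|f-\E[f|Y]\big\|^2 ,
\]
where the norms are those of $L^2(\PP_g)$. We recall that, if two $\sigma$-fields $\mathcal A_1,\mathcal A_2$ have maximal correlation $r<1$, then
\begin{equation}\label{two}
\Var(f)\le\frac1{1-r}\sum_{i=1}^2\big\|f-\E[f|\mathcal A_i]\big\|^2 .
\end{equation}
Indeed, the sum of the two projections has norm at most $1+r$ on functions of mean zero.

We begin with the map that removes the constraint. On paths starting at $\one$, give the tangent vector $s\mapsto x_sh_s$ the squared length $\int|\dot h|^2$. Let $F(x)=\frac12\dd(g^{-1}x_1)^2$. If $g^{-1}x_1=e^z$ with $z$ small, the gradient of $F$ is $h_s=sz$. The gradient flow of $F$ is therefore $\lambda\mapsto x_s\exp(-(1-e^{-\lambda})sz)$, and its limit map is
\[
\Theta(x)_s=x_s\,e^{-sz}.
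\]
Every law on the level set is the image under $\Theta$ of an unconstrained law with almost the same entropy.

\begin{lemma}\label{theta}
Let $\delta>0$ be small. Let $X$ have a law $\rho$ with bounded density with respect to $\nu_g$. Let $z$ be independent of $X$ and uniform on the ball of radius $\delta$ in $\g$, and put $\widetilde X_s=X_se^{sz}$. Then $\Theta(\widetilde X)=X$, and the law $\widetilde\rho$ of $\widetilde X$ satisfies
\[
H(\widetilde\rho\,|P)\le H(\rho|\nu_g)+C(T,\delta).
\]
\end{lemma}

\begin{proof}
Let $j(z)\,dz$ be Haar measure in exponential coordinates. By the Cameron--Martin formula on path groups \cite{MM,Gr1}, in the coordinates $(x,z)\mapsto(x_se^{sz})_s$ the measure $P$ reads
\[
p_T(g)\,j(z)\exp\Big(-\frac{\langle z,w_1(x)\rangle}T-\frac{|z|^2}{2T}\Big)\,\nu_g(dx)\,dz .
\]
Hence $\log(d\widetilde\rho/dP)$ is the sum of $\log(d\rho/d\nu_g)$, of $\langle z,w_1\rangle/T$ and of a bounded term. The middle term has mean zero, because $z$ is centered and independent of $X$, and $w_1$ is integrable.
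\end{proof}

Let $K(x,\cdot)$ be the law of $Y$ given $X=x$. The following estimate is the main step.

\begin{prop}\label{entropy}
For every $T>0$ there are constants $\theta<1$ and $C$ such that, for almost every $g$ and every law $\rho$ with bounded density with respect to $\nu_g$,
\[
H(\rho K|\nu_g)\le\theta\,H(\rho|\nu_g)+C .
\]
\end{prop}

This excludes small invariant sets. Large invariant sets are excluded by the next result, which uses the topology of $G$.

\begin{prop}\label{ergodic}
Under the unconditioned law of the field, a bounded random variable which is almost surely equal both to a function of $X$ and to a function of $Y$ is almost surely a function of $\xi$.
\end{prop}

Both propositions are proved in Appendix~\ref{appB}. We combine them with the following criterion \cite[Theorem 2.1]{Wa}, which builds on \cite{Mi}. An ergodic symmetric Markov operator $Q$ on $L^2(\nu)$ has a spectral gap if, for some $N$,
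\begin{equation}\label{wang}
\inf_{A_1,\dots,A_N}\ \max_{i\le N}\ \frac{\langle 1_{A_i},Q1_{A_i^c}\rangle}{\nu(A_i)}>0 ,
\end{equation}
where the infimum is over disjoint sets of positive measure.

\begin{thm}\label{gap}
For every compact interval $I\subset(0,\infty)$ there is a constant $C$ such that, for every $T\in I$ and almost every $g$,
\[
\Var_{\PP_g}(f)\le C\,\mathcal D(f),\qquad\forall f\in L^2(\PP_g).
\]
\end{thm}

\begin{proof}
Let $\Lambda(T,g)\in[0,\infty]$ be the best constant.

\emph{Step 1: for each $T$, $\Lambda(T,g)$ is finite for almost every $g$.}
Let $Q\phi=\E[\E[\phi(X)|Y]\,|X]$. This is a symmetric, positive semi-definite Markov operator on $L^2(\nu_g)$. Under the unconditioned law, Proposition~\ref{ergodic} and von Neumann's theorem on alternating projections give $Q^k\phi\to\E[\phi|\xi]$ in $L^2$. Applying this to a countable dense family of $\phi$ and disintegrating, we see that $Q$ is ergodic for almost every $g$.

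Let $\nu_g(A)=\alpha>0$ and $\rho=\nu_g(\cdot|A)$. By the entropy inequality, the data processing inequality and Proposition~\ref{entropy},
\[
(\rho Q)(A)\log\frac1\alpha\le H(\rho Q|\nu_g)+\log2\le\theta\log\frac1\alpha+C+\log 2 .
\]
Thus $(\rho Q)(A^c)\ge(1-\theta)/2$ whenever $\alpha$ is small enough. Among $N$ disjoint sets one has measure at most $1/N$, so \eqref{wang} holds for large $N$. Hence $Q$ has a spectral gap. This means that the maximal correlation of $X$ and $Y$ is less than one, and \eqref{two} applies.

\emph{Step 2: uniformity.}
Fix $T_1>0$, and choose $M$ such that $\mathcal G=\{g:\Lambda(T_1,g)\le M\}$ has positive Haar measure. We show that $\Lambda(T,g)$ is essentially bounded, uniformly in $T\in[\frac54T_1,\frac74T_1]$. Finitely many such intervals cover $I$. The constants below depend only on $T_1$, $M$ and $\mathcal G$.

Cut the square at the heights $t_1=1-T_1/T$ and $t_2=T_1/T$. By Lemma~\ref{facts}(1) we obtain, from bottom to top, three fields $\Gamma^1,\Gamma^2,\Gamma^3$, which are independent before conditioning. Their areas lie in $[\frac14T_1,\frac34T_1]$, and their holonomies satisfy $\xi=\xi_3\xi_2\xi_1$.

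Under $\PP_g$ and given $\Gamma^3$, the two lower strips form a field of area $T_1$, conditioned on the holonomy $\xi_3^{-1}g$. Moreover, $X$ is a function of $\Gamma^3$ and of the path $X$ of this smaller field, and the same is true for $Y$. Conditioning on more variables decreases the two terms of $\mathcal D$. Therefore
\[
\E\big[1_{E_3}(f-f_3)^2\big]\le M\mathcal D(f),\qquad f_3=\E[f|\Gamma^3],\quad E_3=\{\xi_3^{-1}g\in\mathcal G\}.
\]
In the same way,
\[
\E\big[1_{E_1}(f-f_1)^2\big]\le M\mathcal D(f),\qquad f_1=\E[f|\Gamma^1],\quad E_1=\{g\xi_1^{-1}\in\mathcal G\}.
\]
Hence $\E[1_{E_1}1_{E_3}(f_1-f_3)^2]\le4M\mathcal D(f)$.

With respect to the unconditioned product law, the law of $(\Gamma^1,\Gamma^3)$ under $\PP_g$ has the density $p_{2T_1-T}(\xi_3^{-1}g\xi_1^{-1})/p_T(g)$. This density is bounded above and below, and the probability of $E_1$ is bounded below. Let $c$ be the unconditioned mean of $f_1$ on $E_1$. Jensen's inequality gives $\E[1_{E_3}(f_3-c)^2]\le C\mathcal D(f)$, and consequently
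\[
\E\big[1_{E_3}(\E[f|X]-c)^2\big]\le C\mathcal D(f).
\]
Finally, $E_3=\{Y_{t_2}\in\mathcal G\}$. By Lemma~\ref{facts}(4), the law of $Y_{t_2}$ given $X$ is a translate of $p_{Tt_2(1-t_2)}$. So $\PP_g(E_3|X)$ is bounded below, and we may remove $1_{E_3}$ from the last estimate. It follows that $\|f-c\|^2\le C\mathcal D(f)$.
\end{proof}

We can now answer (Q1) for rectangles.

\begin{corollary}\label{box}
Let $I\subset(0,\infty)$ be a compact interval. If $m^2\epsilon$ and $n^2\epsilon$ belong to $I$, then \eqref{PI} holds on the $m\times n$ rectangle, for every boundary condition, with $C=C(G,I)$.
\end{corollary}

\begin{proof}
Let $g$ be the holonomy of the boundary condition. Suppose first that $f$ is invariant under gauge transformations at the interior vertices. Two configurations with the same boundary edges and the same $(\Gamma_{ij})$ differ by such a transformation. Hence $f$ is the restriction of a smooth function of $(\Gamma_{ij})$. By gauge invariance and Lemma~\ref{facts}(2), the law of $(\Gamma_{ij})$ under $\mu$ is the law of $(\Gamma(i/m,j/n))$ given $\xi=g$.

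For any fixed smooth function of $(\Gamma_{ij})$, Theorem~\ref{gap} and Proposition~\ref{linear} give \eqref{PI} for almost every $g$. Both sides are continuous in $g$, so it holds for every $g$.

For general $f$, let $\bar f$ be its average over the interior gauge transformations. Then $\mathcal E(\bar f)\le\mathcal E(f)$. Let $\lambda_1$ be the spectral gap of $\Delta$ on $G$. Each vertex meets four edges and each edge has two ends, so the Poincar\'e inequality on the gauge group gives
\[
\|f-\bar f\|^2\le8\lambda_1^{-1}\mathcal E(f).
\]
Since $\Var_\mu(f)=\Var_\mu(\bar f)+\|f-\bar f\|^2$, the proof is complete.
\end{proof}

\section{Spectral gap in large volume}\label{sec4}

\begin{thm}\label{main}
For every $\ell>0$ there is a constant $C=C(G,\ell)$ with the following property. Let $\epsilon>0$ and $m,n\ge\max\{8,\ell\epsilon^{-1/2}\}$. Then \eqref{PI} holds for all smooth $f$ on the $m\times n$ rectangle, for every boundary condition, and on the $m\times n$ torus.

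On $\mathbb Z^2$, \eqref{PI} holds for every $\epsilon>0$ and every smooth function of finitely many edges, with a constant that depends only on $G$.
\end{thm}

\begin{proof}
Put $n_0=\max\{1,\lfloor\ell\epsilon^{-1/2}/8\rfloor\}$. Then $m,n\ge8n_0$ and $n_0^2\epsilon\ge\ell^2/256$. We first treat all rectangles whose sides are at least $n_0$.

\emph{Step 1: sides in $[n_0,16n_0]$.}
If $\epsilon\le\ell^2/64$, Corollary~\ref{box} applies with $I=[\ell^2/256,4\ell^2]$. Otherwise $n_0=1$. The rectangle then has at most $256$ plaquettes, and $p_\epsilon$ is bounded above and below in terms of $\ell$. So \eqref{PI} follows by comparison with Haar measure.

\emph{Step 2: two overlapping blocks.}
Let the rectangle $R$ be the union of two rectangles $R_1,R_2$ of the same height, whose intersection $O$ has area $A>0$. Let $\mathcal A_i$ be generated by the edges which are not interior to $R_i$. By the semigroup property, integrating the plaquette weights of $O$ over its interior edges gives $p_A$ of the holonomy around $O$. The joint law of $\mathcal A_1$ and $\mathcal A_2$ is therefore a product measure multiplied by this factor. Hence it dominates $1/q(A)$ times the product of its marginals, where
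\[
q(A)=\Big(\frac{\max p_A}{\min p_A}\Big)^2\le1+Ce^{-cA},\qquad A\ge\ell^2/256 .
\]
The maximal correlation is thus at most $1-1/q(A)$, and \eqref{two} gives
\begin{equation}\label{blocks}
\Var(f)\le q(A)\big(\E\Var(f|\mathcal A_1)+\E\Var(f|\mathcal A_2)\big).
\end{equation}

\emph{Step 3: bisection.}
Fix a height of at least $n_0$. Let $\Lambda(L)$ be the largest Poincar\'e constant among all widths in $[n_0,L]$ and all boundary conditions. Let $L=\lambda n_0$ with $\lambda\ge16$, and consider a rectangle whose width lies in $(L,3L/2]$.

Between the abscissas $L/2$ and $L$ we can place $N=\lfloor\sqrt\lambda/4\rfloor$ vertical strips of width $n_0\lfloor\sqrt\lambda\rfloor$, with disjoint interiors. Each strip is the overlap of two rectangles whose widths lie in $[n_0,L]$, and has area at least $\ell^2\lfloor\sqrt\lambda\rfloor/256$. We apply \eqref{blocks} to each of these decompositions and take the average. An edge is counted twice in at most one of them, so
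\[
\Lambda(3L/2)\le\Big(1+\frac1N\Big)\big(1+Ce^{-c\sqrt\lambda}\big)\Lambda(L).
\]
The product of these factors over $\lambda=16(3/2)^k$, $k\ge0$, converges. Hence $\sup_L\Lambda(L)\le C\Lambda(16n_0)$. Together with Step 1, this covers all widths for heights in $[n_0,16n_0]$. The same argument in the vertical direction then covers all heights.

\emph{Step 4: tori and the plane.}
Integrating out the interior of an annulus of area $A$, with boundary holonomies $h$ and $h'$, gives
\[
\int_Gp_A(hkh'^{-1}k^{-1})\,dk ,
\]
which lies between $\min p_A$ and $\max p_A$. Cover the torus by two cylinders which overlap in two disjoint annuli of width $n_0$. Then \eqref{blocks} holds with $q(A)^2$ in place of $q(A)$. In the same way, cover each cylinder by two rectangles which overlap in two disjoint strips of width $n_0$. This reduces the torus to rectangles with sides at least $n_0$.

The annulus formula also shows that, when a rectangle with frozen boundary increases to $\mathbb Z^2$, the density of its marginal on a fixed smaller rectangle converges uniformly to that of $\mu$. We take $\ell=1$ and pass to the limit in \eqref{PI}.
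\end{proof}

\begin{remark}
We make three comments on Theorem~\ref{main}.
\begin{enumerate}
\item The order of the bound is optimal. An edge variable with an interior endpoint is Haar distributed, so the gap is at most $\lambda_1$. It therefore stays between two positive constants for all $\epsilon$.
\item The stationary dynamics $U(t)$ satisfies
\[
\mathrm{Cov}\big(f(U(0)),f(U(t))\big)\le e^{-t/C}\Var_\mu(f).
\]
Since $C$ does not depend on $\epsilon$, this estimate passes to any continuum limit, for those bounded observables whose two-time distributions converge.
\item The paths $X$ and $Y$ are homotopic through the field $\Gamma$. If $G$ is not simply connected, their common homotopy class is a non-trivial invariant, and Theorem~\ref{gap} is false. On the lattice this corresponds to the well-known freezing of the topological charge.
\end{enumerate}
\end{remark}

\section{Conclusions}\label{sec5}

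We have shown that the Langevin dynamics of two-dimensional Yang--Mills theory, with a simply connected structure group, has a spectral gap which survives both the continuum limit and the infinite volume limit. The proof never differentiates a rough parallel transport in a direction where that would require renormalization. Each of the two degenerate dynamics is analyzed in its own axial gauge, and the two are linked only through an entropy estimate.

Three questions remain open. First, our constant is not explicit, because Proposition~\ref{ergodic} is qualitative. In particular, we do not know its dependence on $N$ for $SU(N)$. Second, we have not proved a log-Sobolev inequality. Third, the embedding in a Brownian sheet is specific to the heat kernel action, and the Wilson action would need an additional comparison.

\appendix
\section{Useful facts about the field $\Gamma$}\label{appA}

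For continuous semimartingales $v$ and $v'$, the product rule gives
\begin{equation}\label{dev}
\dev(v+v')=\dev\Big(\int\Ad(\dev(v))\circ dv'\Big)\,\dev(v).
\end{equation}
We use this in two situations. If $v'$ is absolutely continuous, the first factor on the right is a path of speed $|\dot v'|$. If $v'$ is a Brownian motion independent of $v$, then $\Ad$-invariance and L\'evy's theorem show that the first factor is a Brownian motion on $G$ of the same variance, independent of $v$.

\begin{proof}[Proof of Lemma~\ref{facts}]
(1) Apply \eqref{dev} with $v=\omega(\cdot,t_0)$ and $v'=\omega(\cdot,t)-\omega(\cdot,t_0)$. Given $\mathcal F_{t_0}$, the rotated increments again form a Brownian sheet.

(2) The variables $U_{ij}$ with different $i$ depend on disjoint parts of the sheet. By the argument for (1), the increments $U_{ij}U_{i,j-1}^{-1}$ are independent with density $p_{T/(mn)}=p_\epsilon$. This is the measure \eqref{ym} in the axial gauge.

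(3) Reflection in the diagonal preserves \eqref{ym} on a square and maps $\Gamma_{ij}$ to $\Gamma_{ji}^{-1}$. By (2), the two fields have the same law on every regular grid. Both have continuous versions, by Kolmogorov's criterion.

(4) Apply \eqref{dev} with $v=tw$ and $v'=\beta(\cdot,t)$.

(5) The first claim follows from (1). Along partitions of mesh tending to zero, $B$ is the $L^2$ limit of the partial sums of $\Log(Y_{t_{j+1}}Y_{t_j}^{-1})$. By \eqref{dev}, we have $Y_{t_{j+1}}Y_{t_j}^{-1}=\dev(V^j)_1$, where
\[
V^j_s=\int_0^s\Ad(\Gamma(r,t_j))\,d_r\big(\omega(r,t_{j+1})-\omega(r,t_j)\big).
\]
The errors $\Log\dev(V^j)_1-V^j_1$ are independent, and by It\^o's formula they have variance $O((t_{j+1}-t_j)^2)$. Their means are $\Ad$-invariant and hence zero. So $B$ is the limit of the partial sums of $V^j_1$, which are Riemann sums for the stated integral.
\end{proof}

Since $\g$ is semisimple, the Casimir operator of the adjoint representation is positive definite. There is therefore $c_0>0$ such that a Brownian motion $\Xi$ of variance $\sigma$ on $G$ satisfies
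\begin{equation}\label{casimir}
\big\|\E\Ad(\Xi_r^{-1}\Xi_{r'})\big\|\le e^{-c_0\sigma|r-r'|}.
\end{equation}

We also use two standard heat kernel estimates, valid for $0<r\le T$. The first is $|\nabla\log p_r|\le C/r$ \cite[Section 5.5]{Hs}. The second is $r\nabla\log p_r=-\frac12\nabla\dd^2+O(r)$, uniformly near $\one$. It follows by differentiating the short time expansion \cite{Lu}.

\section{Proofs in Section~\ref{sec3}}\label{appB}

We use two facts about entropy \cite{Fo,Le}.
\begin{itemize}
\item[(E1)] Under a law of finite entropy $H$ relative to Wiener measure of variance $T$, the canonical process is a Brownian motion plus $\int u$, with $u$ adapted and $\E\int|u|^2=2TH$.
\item[(E2)] Suppose that a process on $G$ has drift $c$ in some filtration, and variance $T$. Then its entropy relative to the diffusion with a bounded Markov drift $b$ is at most $\frac1{2T}\E\int|c-b|^2$, with $b$ evaluated along the process.
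\end{itemize}

\begin{proof}[Proof of Proposition~\ref{entropy}]
Constants $C$ may depend on $T$, but not on $g$, $\rho$ or $t$. We write $\tau=1-t$, and $\|\cdot\|$ is the $L^2$ norm. For fixed $t<1$ define
\[
Z_s=\int_0^s\Ad(\Gamma(r,t))\,d_r\big(w_r-\omega(r,t)\big),\qquad D_s=X_s\Gamma(s,t)^{-1}.
\]
By \eqref{dev}, $D=\dev(Z)$. We write $Z_1^t$ for $Z_1$ when the dependence on $t$ matters.

\emph{Step 1: the drift of $Y$ given $X$.}
Work first under the unconditioned law. Let $\Phi$ be a smooth bounded cylindrical function of $w$, with Malliavin derivative $\Phi'(s)$. Let $\eta_t$ be bounded, $\mathcal F_t$-adapted and zero near $t=1$. By Lemma~\ref{facts}(5) and Gaussian integration by parts,
\[
\E\Big[\Phi\int\langle\eta_t,dB_t\rangle\Big]=T\,\E\iint\langle\eta_t,\Ad(\Gamma(s,t))\Phi'(s)\rangle\,ds\,dt .
\]
The variable $\langle\eta_t,Z_1^t\rangle$ is a Wiener integral over $[0,1]\times[t,1]$ with an $\mathcal F_t$-measurable integrand. Therefore
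\[
\E\big[\Phi\langle\eta_t,Z_1^t\rangle\big]=T\tau\,\E\int\langle\eta_t,\Ad(\Gamma(s,t))\Phi'(s)\rangle\,ds .
\]
Comparing the two identities, we find that $B$ is a Brownian motion with drift $Z_1^t/\tau$ in the filtration $\mathcal F_t\vee\sigma(X)$. Since $X$ is known at time zero, this remains true given $X=x$, for almost every $x$.

From now on $X$ has law $\rho$, and $\beta$ is independent of $X$. Then $D_1=gY_t^{-1}$. The drift $b_t$ of the bridge $\nu_g$, evaluated along $Y$, is given by
\[
\langle b_t,\zeta\rangle=T\frac{d}{d\lambda}\Big|_{\lambda=0}\log p_{T\tau}(D_1e^{-\lambda\zeta}).
\]
The heat kernel estimates of Appendix~\ref{appA} yield
\begin{equation}\label{bridge}
|b_t|\le C/\tau,\qquad|\tau b_t-\Log D_1|\le C\big(\tau+\dd(D_1)^2\big).
\end{equation}
Applying (E2) on $[0,t_*]$ and letting $t_*\to1$, we obtain
\begin{equation}\label{ent}
H(\rho K|\nu_g)\le\frac1{2T}\int_0^1\big\|Z_1^t/\tau-b_t\big\|^2dt .
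\end{equation}

\emph{Step 2: removing the constraint.}
Let $z$ and $\widetilde X$ be as in Lemma~\ref{theta}, with $z$ independent of $(X,\beta)$. Put $\widetilde H=H(\widetilde\rho\,|P)$. We have $\widetilde X=\dev(\widetilde w)$, where
\[
d\widetilde w=\Ad(e^{-sz})\,dw+z\,ds .
\]
Define $\widetilde\beta$ by $d_s\widetilde\beta=\Ad(e^{-sz})\,d_s\beta$. It has the law of $\beta$ and is independent of $(X,z)$. Build $\widetilde\omega,\widetilde\Gamma,\widetilde Z,\widetilde D$ from $(\widetilde w,\widetilde\beta)$ in the same way as $\omega,\Gamma,Z,D$ were built from $(w,\beta)$.

The path $s\mapsto\Gamma(s,t)e^{sz}$ is the development of $\widetilde\omega(s,t)+\tau sz$. By \eqref{dev},
\[
\Gamma(s,t)e^{sz}=k_s\widetilde\Gamma(s,t),
\]
where $k_0=\one$ and $k$ has speed $\tau|z|\le\tau\delta$. Consequently
\[
D_1=\widetilde D_1k_1^{-1},\qquad dZ_s=\Ad(k_s)\big(d\widetilde Z_s-\tau\Ad(\widetilde\Gamma(s,t))z\,ds\big).
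\]
Integrating by parts in $s$, we get
\begin{equation}\label{compare}
\mathrm{dist}(D_1,\widetilde D_1)\le\tau\delta,\qquad
\|Z_1-\widetilde Z_1\|\le C_0\,\delta\tau\Big(1+\sup_s\|\widetilde Z_s\|\Big),
\end{equation}
where $C_0$ depends only on $G$.

\emph{Step 3: averaging of the drift.}
By (E1), $\widetilde w=W+\int u\,ds$, where $u$ is adapted to $\widetilde X$ and $\E\int|u|^2=2T\widetilde H$. Since $\widetilde w-\widetilde\omega(\cdot,t)=\tau\widetilde w-\widetilde\beta(\cdot,t)$, we have
\begin{equation}\label{split}
\widetilde Z_s=N_s+\tau\int_0^s\Ad(\widetilde\Gamma(r,t))u_r\,dr .
\end{equation}
Here $N$ is a Brownian motion in $s$, of variance $T\tau^2+Tt\tau=T\tau$.

As in Lemma~\ref{facts}(4), $\Ad(\widetilde\Gamma(r,t))u_r=\Ad(\Xi_r)u_r^*$. The process $u^*$ is a function of $\widetilde X$ with $|u^*_r|=|u_r|$, and $\Xi$ is a Brownian motion of variance $Tt\tau$, independent of $\widetilde X$. Conditioning on $\widetilde X$ and using \eqref{casimir} and Schur's test, we find
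\[
\E\Big|\int_0^s\Ad(\Xi_r)u^*_r\,dr\Big|^2\le\E\iint e^{-c_0Tt\tau|r-r'|}|u_r||u_{r'}|\,dr\,dr'\le2T\kappa(t)\widetilde H ,
\]
where
\[
\kappa(t)=\max_{r\in[0,1]}\int_0^1e^{-c_0Tt\tau|r-r'|}dr'<1,\qquad 0<t<1 .
\]
Therefore
\begin{equation}\label{bulk}
\sup_s\|\widetilde Z_s\|\le C\sqrt\tau+\tau\big(2T\kappa(t)\widetilde H\big)^{1/2}.
\end{equation}

\emph{Step 4: cancellation near $t=1$.}
By \eqref{split} and \eqref{dev},
\[
\dd(\widetilde D_s)\le\dd(\dev(N)_s)+\tau\int_0^1|u| .
\]
We have $\E\,\dd(\dev(N)_s)^4\le C\tau^2$, and $\dd$ is bounded on $G$. Hence
\begin{equation}\label{fourth}
\E\,\dd(\widetilde D_s)^4\le C\tau^2(1+\widetilde H).
\end{equation}
Let $\Log'(D)\zeta$ be the derivative of $\Log(De^{\lambda\zeta})$ at $\lambda=0$. Then $|\Log'(D)-\mathrm{id}|\le C\dd(D)$. It\^o's formula gives
\[
\Log\widetilde D_1-\widetilde Z_1=\int_0^1\big(\Log'(\widetilde D_s)-\mathrm{id}\big)\,d\widetilde Z_s+\frac{T\tau}2\int_0^1\Delta\Log(\widetilde D_s)\,ds .
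\]
We insert \eqref{split}. The martingale part has second moment at most $C\tau\sup_s\E\,\dd(\widetilde D_s)^2$, which is controlled by \eqref{fourth}. The remaining terms are bounded by $C\tau(1+\int|u|)$. Thus
\[
\|\Log\widetilde D_1-\widetilde Z_1\|^2\le C\tau^2(1+\widetilde H).
\]
Combining this with \eqref{bridge}, \eqref{compare}, \eqref{bulk} and \eqref{fourth}, we obtain
\begin{equation}\label{end}
\|Z_1^t/\tau-b_t\|^2\le C_1(1+\widetilde H),\qquad 0<t<1,
\end{equation}
where $C_1$ does not depend on $\delta$.

\emph{Step 5: conclusion.}
Fix $\tau_0\in(0,1)$. For $\tau\ge\tau_0$, the estimates \eqref{bridge}, \eqref{compare} and \eqref{bulk} give
\[
\|Z_1^t/\tau-b_t\|\le C(\tau_0)+(1+C_0\delta)\big(2T\kappa(t)\widetilde H\big)^{1/2}.
\]
For $\tau<\tau_0$ we use \eqref{end}. Then \eqref{ent} and Young's inequality yield
\[
H(\rho K|\nu_g)\le\theta\widetilde H+C(\delta,\tau_0),\qquad
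\theta=(1+\delta)(1+C_0\delta)^2\int_0^1\kappa(t)\,dt+\frac{C_1\tau_0}{2T}.
\]
Since $\int_0^1\kappa<1$, we have $\theta<1$ for small $\delta$ and $\tau_0$. Lemma~\ref{theta} completes the proof.
\end{proof}

For the second proof we need the theorem of Gross \cite{Gr2}. Let $\mathcal K$ be the group of finite energy loops in $G$ based at $\one$. If $G$ is compact and simply connected, then a measurable function which is $\nu_{\one}$-almost surely invariant under left multiplication by each element of $\mathcal K$ is constant. The same holds for every $\nu_g$. Indeed, right multiplication by a smooth path from $\one$ to $g$ commutes with the action of $\mathcal K$, and maps $\nu_{\one}$ to a measure equivalent to $\nu_g$ \cite{MM}.

\begin{proof}[Proof of Proposition~\ref{ergodic}]
Suppose that $\Phi(Y)=\Phi_0(X)$ almost surely, with $\Phi$ bounded. Let $k(t)=\phi(t)\zeta$, where $\zeta\in\g$ and $\phi\in C_c^\infty(0,1)$. Put $S=\int\langle\dot k,dB\rangle$. For a smooth cylindrical function $\Psi$ of $Y$, let $\partial_k\Psi$ be the derivative of $\Psi(e^{\lambda k}Y)$ at $\lambda=0$. We claim that
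\begin{equation}\label{weak}
\E[\Phi\,\partial_k\Psi]=T^{-1}\E[\Phi\,\Psi S].
\end{equation}

Let $0<\delta<1$ and $h(s,t)=\min(s/\delta,1)\,k(t)$. Shifting $\omega$ in the direction $h$ leaves $X$ unchanged, and hence also $\Phi$. It moves $Y_t$ with velocity $(\alpha_tk(t))\,Y_t$, where
\[
\alpha_t=\frac1\delta\int_0^\delta\Ad(\Gamma(s,t))\,ds .
\]
Gaussian integration by parts in $\beta$ gives
\[
\E[\Phi\,\partial_{\alpha k}\Psi]=\E[\Phi\Psi M],\qquad M=\frac1{T\delta}\int_0^1\!\!\int_0^\delta\langle\dot k(t),\omega(ds,dt)\rangle .
\]
The variance of $M$ diverges as $\delta\to0$, but its covariation with $B$ stays bounded. Since $Y$ and $B$ generate the same filtration, we can write $\Phi\Psi=\E[\Phi\Psi]+\int\langle\eta_t,dB_t\rangle$ with $\E\int|\eta|^2<\infty$. By Lemma~\ref{facts}(5),
\[
\E[\Phi\Psi M]=\E\int\langle\eta_t,\alpha_t\dot k(t)\rangle\,dt .
\]
As $\delta\to0$, we have $\alpha_t\to\mathrm{id}$ boundedly. The right-hand side therefore converges to $\E\int\langle\eta,\dot k\rangle\,dt=T^{-1}\E[\Phi\Psi S]$. This proves \eqref{weak}.

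The cylindrical functions $S_N=\sum_j\langle\dot k(t_j),\Log(Y_{t_{j+1}}Y_{t_j}^{-1})\rangle$ converge to $S$ in $L^2$ as the mesh tends to zero. Because $k$ and $\dot k$ commute, $\partial_kS_N$ converges boundedly to $\gamma=\int|\dot k|^2$. So \eqref{weak} extends to $\chi(S)\Psi$ for smooth compactly supported $\chi$, with $\partial_kS=\gamma$. By truncation it extends further to
\[
\Psi_\lambda=\Psi(e^{-\lambda k}Y)\,J_\lambda,\qquad J_\lambda=\exp\Big(\frac{\lambda S}T-\frac{\lambda^2\gamma}{2T}\Big).
\]
Here $J_\lambda$ is the density of the law of $e^{\lambda k}Y$ with respect to that of $Y$. A direct calculation gives $\partial_\lambda\Psi_\lambda=-\partial_k\Psi_\lambda+T^{-1}S\Psi_\lambda$. By \eqref{weak}, the quantity
\[
\E[\Phi\Psi_\lambda]=\E[\Phi(e^{\lambda k}Y)\Psi(Y)]
\]
does not depend on $\lambda$. As $\Psi$ is arbitrary, $\Phi(e^kY)=\Phi(Y)$ almost surely.

The group $\mathcal K$ is connected, since $G$ is simply connected. Each loop close to the constant loop is a product $\prod_ae^{\phi_a\zeta_a}$, where $(\zeta_a)$ is a basis of $\g$ and $\phi_a\in H^1_0(0,1)$. Hence countably many of the loops $e^k$ generate a dense subgroup of $\mathcal K$. For almost every $g$, the function $\Phi$ is $\nu_g$-almost surely invariant under this subgroup. The Cameron--Martin densities depend continuously on the loop \cite{MM}, so the action is continuous in probability and $\Phi$ is invariant under all of $\mathcal K$. By the theorem of Gross, $\Phi$ is $\nu_g$-almost surely constant, and so it is a function of $\xi$.
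\end{proof}

\begin{thebibliography}{99}
\bibitem{BD} R. Bauerschmidt and B. Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. \emph{Comm. Pure Appl. Math.} 77, 2024.
\bibitem{BCC} L. Bertini, N. Cancrini and F. Cesi. The spectral gap for a Glauber-type dynamics in a continuous gas. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 38, 2002.
\bibitem{CCHS} A. Chandra, I. Chevyrev, M. Hairer and H. Shen. Langevin dynamic for the 2D Yang--Mills measure. \emph{Publ. Math. IH\'ES} 136, 2022.
\bibitem{CS} I. Chevyrev and H. Shen. Invariant measure and universality of the 2D Yang--Mills Langevin dynamic. arXiv:2302.12160.
\bibitem{Dr} B. K. Driver. YM$_2$: continuum expectations, lattice convergence, and lassos. \emph{Comm. Math. Phys.} 123, 1989.
\bibitem{DS} B. K. Driver and V. K. Srimurthy. Absolute continuity of heat kernel measure with pinned Wiener measure on loop groups. \emph{Ann. Probab.} 29, 2001.
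\bibitem{Fo} H. F\"ollmer. An entropy approach to the time reversal of diffusion processes. In \emph{Stochastic Differential Systems}, Springer, 1985.
\bibitem{Gr1} L. Gross. Logarithmic Sobolev inequalities on loop groups. \emph{J. Funct. Anal.} 102, 1991.
\bibitem{Gr2} L. Gross. Uniqueness of ground states for Schr\"odinger operators over loop groups. \emph{J. Funct. Anal.} 112, 1993.
\bibitem{GKS} L. Gross, C. King and A. Sengupta. Two dimensional Yang--Mills theory via stochastic differential equations. \emph{Ann. Physics} 194, 1989.
\bibitem{Hs} E. P. Hsu. \emph{Stochastic Analysis on Manifolds}. Amer. Math. Soc., 2002.
\bibitem{Le} J. Lehec. Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 49, 2013.
\bibitem{Lu} M. Ludewig. Strong short-time asymptotics and convolution approximation of the heat kernel. \emph{Ann. Global Anal. Geom.} 55, 2019.
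\bibitem{MM} M.-P. Malliavin and P. Malliavin. Integration on loop groups I. Quasi invariant measures. \emph{J. Funct. Anal.} 93, 1990.
\bibitem{Ma} F. Martinelli. Lectures on Glauber dynamics for discrete spin models. \emph{Lecture Notes in Math.} 1717, Springer, 1999.
\bibitem{Mi} L. Miclo. On hyperboundedness and spectrum of Markov operators. \emph{Invent. Math.} 200, 2015.
\bibitem{No} J. R. Norris. Twisted sheets. \emph{J. Funct. Anal.} 132, 1995.
\bibitem{PW} G. Parisi and Y. S. Wu. Perturbation theory without gauge fixing. \emph{Sci. Sinica} 24, 1981.
\bibitem{Se} A. Sengupta. The Yang--Mills measure for $S^2$. \emph{J. Funct. Anal.} 108, 1992.
\bibitem{SZZ} H. Shen, R. Zhu and X. Zhu. A stochastic analysis approach to lattice Yang--Mills at strong coupling. \emph{Comm. Math. Phys.} 400, 2023.
\bibitem{Wa} F.-Y. Wang. Criteria of spectral gap for Markov operators. \emph{J. Funct. Anal.} 266, 2014. arXiv:1305.4460.
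\bibitem{Zh} W. Zhang. Ergodic SDEs on submanifolds and related numerical sampling schemes. arXiv:1702.08064.
\end{thebibliography}
\end{document}
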